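\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}[teo]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\so}{\mathfrak{so}(N)}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Spiral blow-up for a quasilinear heat equation]{Spiral blow-up for a quasilinear heat equation with a global or localized reaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that blow-up for the equation
$$
u_t=\Delta u^m+a(x)u^p,\qquad a=\mathbf 1_{B_L},\quad 0<L\le\infty,
$$
need not be asymptotically self-similar. For every $m>1$ and $N\ge3$ there are intervals of exponents $p$, accumulating at $m$ from above, for which the equation with $a\equiv1$ has a positive integrable solution that rotates while it collapses to a point. The same behaviour arises from smooth compactly supported data, for every $L$. In particular the rescaled equation has no strict Lyapunov functional, in contrast with the cases $m=1$ and $p=m$.

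Keywords: Quasilinear diffusion equations, blow-up, self-similarity, spiral waves.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about nonnegative solutions of the problem
\begin{equation}\label{main}
\left\{\begin{array}{ll}
u_t=\Delta u^m+a(x)u^p,\qquad &x\in\R^N,\ t>0,\\
u(x,0)=u_0(x),
\end{array}\right.
\end{equation}
where $p>m>1$ and $a$ is the characteristic function of the ball $B_L$. The value $L=\infty$ is allowed, and gives the classical model of \cite{SGKM}. We use the standard local theory of bounded weak solutions: existence, comparison and continuous dependence, see \cite{SGKM,V}.

For $L<\infty$ and $N\ge2$, global existence and blow-up are separated by the exponent $p_0=m$. Ferreira and de Pablo \cite{FP} studied the side $p\le p_0$. They predicted the grow-up rates by rescaling the solution and assuming that the rescaled orbit settles down to a stationary state. The same principle guides most of the asymptotic theory of \eqref{main}. We show that it fails immediately above $p_0$.

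Let $u$ blow up at the origin at time $T$. Put $\alpha=\frac1{p-1}$, $\beta=\frac{p-m}{2(p-1)}$ and
\begin{equation}\label{scaling}
u(x,t)=\Big(\frac\alpha{T-t}\Big)^{\alpha}U(y,s),\qquad y=\frac{c_*x}{(T-t)^\beta},\quad s=-\beta\log(T-t),
\end{equation}
where $c_*^2=\frac\beta m\alpha^{-(m-1)\alpha}$. Then
\begin{equation}\label{resc}
U_s=\frac1m\Delta U^m-y\cdot\nabla U+\frac2{p-m}(U^p-U),
\end{equation}
except that for $L<\infty$ the term $U^p$ acts only in $|y|<c_*Le^s$. The stationary solutions of \eqref{resc} are the \emph{self-similar profiles}. Blow-up is \emph{asymptotically self-similar} if $U(\cdot,s)$ approaches the set of these profiles as $s\to\infty$.

For $m=1$ this holds whenever $U$ is bounded, by the weighted energy of Giga and Kohn \cite{GK}. For $p=m$ no rescaling of $x$ is needed and there is again an energy; convergence without symmetry assumptions is due to Cort\'azar, del Pino and Elgueta \cite{CPE1,CPE2}. In one space dimension, intersection comparison and the Lyapunov functionals of Zelenyak \cite{Z} are available. See \cite[Chapter IV]{SGKM} for results in that setting, and \cite{FPV} for a localized reaction. Much is also known about radial profiles, see for instance \cite{SGKM,IS}. For $p>m>1$ and nonradial solutions no substitute for the energy was known, and as far as we know the question of asymptotic self-similarity was open.

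Our answer is negative. It concerns exponents slightly below
$$
p_n=m+\frac{m-1}{n-1},\qquad n=2,3,\dots
$$
We write $\so$ for the skew-symmetric matrices and $D_Xf=Xy\cdot\nabla f$ for $X\in\so$. The notation $f\sim g$ means that $f/g$ lies between two positive constants.

\begin{teo}\label{teo-spiral}
Let $N\ge3$ and $m>1$. For every large integer $n$ there is $p_n'\in(m,p_n)$ with the following property. If $p_n'<p<p_n$, there exist $\Omega\in\so$ and a smooth positive function $F$ on $\R^N$ such that
$$
U(y,s)=F(e^{s\Omega}y)
$$
solves \eqref{resc}, and
$$
D_\Omega F\not\equiv0,\qquad F(y)\sim(1+|y|)^{-\frac2{p-m}}.
$$
\end{teo}

The corresponding solution $u$ of \eqref{main}, with $L=\infty$, is carried into the origin along logarithmic spirals. For large $n$ it is integrable, and $p$ lies below both $m+2/N$ and the Sobolev exponent $m\frac{N+2}{N-2}$.

If $N=3$ then $U$ is a nonconstant periodic orbit of \eqref{resc}, so $u$ is discretely self-similar but not self-similar. In any dimension the orbit is recurrent, since $e^{s_j\Omega}\to I$ along a sequence $s_j\to\infty$. Hence \emph{no continuous functional decreases strictly along the nonstationary bounded orbits of} \eqref{resc}.

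The phenomenon depends neither on the tail of $F$ nor on the reaction far from the origin.

\begin{teo}\label{teo-data}
The numbers $p_n'$ can be chosen so that the following also holds. For $p_n'<p<p_n$ and every $0<L\le\infty$ there is a nonnegative $u_0\in C_c^\infty(\R^N)$ whose solution blows up at a finite time $T$, only at the origin, with $\|u(\cdot,t)\|_\infty\sim(T-t)^{-\alpha}$, and
$$
\lim_{s\to\infty}\ \sup_{y\in\R^N}|U(y,s)-F(e^{s\Omega}y)|=0.
$$
There is no sequence $s_j\to\infty$ along which $U(\cdot,s_j)$ converges to a self-similar profile.
\end{teo}

The spiral ansatz is not new. It was derived from the symmetries of the equation by Bakirova, Dimova, Dorodnitsyn, Kurdyumov, Samarskii and Svirshchevskii \cite{B}, and planar spiral structures were studied numerically in \cite{DKKV}; see the survey \cite{DDV}. We know of no earlier existence proof. We make no claim of stability, our intervals of exponents are not explicit, and the case $N=2$ remains open.

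Let us explain the mechanism. Put $\kappa=1/\beta$. The linearization of \eqref{resc} at $U=1$ is $\Delta-y\cdot\nabla+\kappa$. At $p=p_n$ we have $\kappa=2n$, and the kernel consists of the Hermite polynomials of degree $2n$. Bifurcation from the constant at such exponents is a familiar idea for radial profiles, compare \cite{BG}. For a rotating solution the bifurcation equation is
\begin{equation}\label{alg}
P-P\bullet P=D_XP,
\end{equation}
where $P$ is a homogeneous polynomial of degree $2n$ and $\bullet$ is an explicit product. We need $P>0$, so that the profile can be continued to infinity, and $D_XP\ne0$.

The power $(e\cdot y)^{2n}$, $|e|=1$, solves \eqref{alg} with $X=0$. For large $n$ it is a narrow bump on the sphere. We place many such bumps along a balanced network of geodesic arcs, in the spirit of the construction of Ao, Musso, Pacard and Wei \cite{AMPW} for elliptic equations. The interactions of pairs of bumps obey the law of action and reaction, so they produce no rotation. Those of triples do not obey it. We choose the network so that one triple dominates all the others, and its torque forces $X\ne0$.

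Equation \eqref{alg} is solved in Section~\ref{sect-pol}. Section~\ref{sect-prof} constructs the profile $F$, and Section~\ref{sect-data} treats compactly supported data and localized reactions.

\section{Special polynomials}\label{sect-pol}

We identify a real homogeneous polynomial $V$ of degree $d$ with its symmetric $d$-linear form. Inserting vectors $f_1,\dots,f_k$ gives a form $V[f_1\cdots f_k]$ of degree $d-k$, and $V(y)=V[y^d]$. We write $\tr V$ for the contraction of two indices, and $\langle\cdot,\cdot\rangle$, $\|\cdot\|$ for the Euclidean product and norm of tensors. A vector $e$ also stands for the polynomial $e\cdot y$. Thus $\|VR\|\le\|V\|\|R\|$, and multiplication by $e$ and by $|y|^2$ are adjoint to insertion of $e$ and to $\tr$.

Let $\cP$ be the space of homogeneous polynomials of degree $2n$. For $0<\lambda<1$ we define a commutative product on $\cP$ by
\begin{multline*}
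(P\bullet R)(y)=(1-\lambda)\langle P[y^n],R[y^n]\rangle\\
+\tfrac\lambda2\langle P[y^{n+1}],(\tr R)[y^{n-1}]\rangle+\tfrac\lambda2\langle R[y^{n+1}],(\tr P)[y^{n-1}]\rangle .
\end{multline*}

\begin{teo}\label{teo-pol}
Let $N\ge3$ and $\lambda=\lambda_n\to\lambda_*\in(0,1)$. For every large $n$ the map
$$
\cF:\cP\times\so\to\cP,\qquad\cF(P,X)=P-P\bullet P-D_XP,
$$
has a zero at which $P>0$ in $\R^N\setminus\{0\}$, $D_XP\ne0$, and the derivative of $\cF$ is onto.
\end{teo}

In this section constants do not depend on $n$, and $o(1)$ refers to $n\to\infty$. We put $q=n-\lceil n^{2/3}\rceil$.

We first collect some elementary facts. Let $z$ range over the unit sphere of $\mathbb C^N$. Then $|V(z)|\le\|V\|$, and one checks on monomials that
\begin{equation}\label{sphere}
\langle V,R\rangle=\binom{d+N-1}{N-1}\times\text{mean of }V(z)\overline{R(z)}.
\end{equation}
By duality, for $V\in\cP$ and $k\ge0$,
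\begin{equation}\label{insert}
\|V[f_1\cdots f_k]\|\le Cn^N\max_z|V(z)|\prod_a|f_a\cdot z|.
\end{equation}
The sum $\sum_a|f_a\cdot z|^2$ is at most the Hilbert--Schmidt norm of the Gram matrix of the $f_a$. The inequality between the means then gives
\begin{equation}\label{amgm}
\prod_{a=1}^r|f_a\cdot z|\le\Big(r^{-2}\sum_{a,b=1}^r(f_a\cdot f_b)^2\Big)^{r/4}.
\end{equation}
For unit vectors $e,f$ we have
\begin{equation}\label{prod}
e^{2n}\bullet f^{2n}=(e\cdot f)^{n-1}e^{n-1}f^{n-1}\big((1-\lambda)(e\cdot f)\,ef+\tfrac\lambda2(e^2+f^2)\big),
\end{equation}
so that $e^{2n}\bullet e^{2n}=e^{2n}$. Finally, when $k$ copies of a vector $x$ are inserted in $P\bullet R$, the symmetrization distributes them among the free indices of the two factors. Hence
\begin{equation}\label{urn}
\|(P\bullet R)[x^k]\|\le\sqrt N\;\mathbb E\big(\|P[x^{k-J}]\|\,\|R[x^J]\|\big).
\end{equation}
Here $J$ counts the white balls in $k$ draws without replacement from an urn of $2n$ balls, of which $n-1$, $n$ or $n+1$ are white with probabilities $\frac\lambda2$, $1-\lambda$, $\frac\lambda2$.

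\subsection{Linearization at one bump}

Let $g(\xi)=\prod_{j\ge0}\big(1+\frac{\lambda_*}24^{-j}\xi\big)$.

\begin{lema}\label{lem-bump}
Let $|e|=1$, $MV=e^{2n}\bullet V$, and let $n$ be large.

{\rm(i)} $M=M^0+O(1/n)$, where $M^0$ is symmetric with spectrum in $[0,\frac13]\cup\{\frac12,1\}$. The eigenspace of $\frac12$ is $\cK_e=\{e^{2n-1}v:v\perp e\}$. Moreover
$$
|M^0V(z)|\le|e\cdot z|^{n-1}\|V\|,\qquad\|MV\|+\|M^0V\|\le C\|V[e^q]\|.
$$

{\rm(ii)} For $v\perp e$ there is $Z_v\in\cP$, linear in $v$ and $O(N)$-equivariant in $(e,v)$, such that $2M^*Z_v=Z_v$ and $\langle2n\,e^{2n-1}v',Z_v\rangle=v'\cdot v$ for $v'\perp e$. If $|v|=|f|=1$ then
\begin{align*}
|\langle V,Z_v\rangle|&\le C\|V[e^{n+q+1}]\|,\\
|\langle V\bullet R,Z_v\rangle|&\le C\|V[e^q]\|\,\|R[e^q]\|,\\
|\langle f^{2n}\bullet V,Z_v\rangle|&\le C|e\cdot f|^q\,\|V[e^qf^q]\|,
\end{align*}
up to additive errors $Ce^{-n^{5/4}}\|V\|$, multiplied by $\|R\|$ in the second line.

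{\rm(iii)} Let $f_1,f_2$ be unit vectors with $\omega=(f_1\cdot f_2)(f_1\cdot e)(f_2\cdot e)\ne0$. Put $t_a=f_a/(f_a\cdot e)-e$ and
$$
\xi=\frac{(f_1\cdot e)^2+(f_2\cdot e)^2}\omega-2,\quad\eta=|t_1+t_2|^2,\quad G=\Big(1+\frac{\lambda_*}2\xi\Big)g\Big(\frac\eta4\Big).
$$
Then $\omega^{-n}\langle2f_1^{2n}\bullet f_2^{2n},Z_v\rangle\to G\,(t_1+t_2)\cdot v$, locally in $C^1$.
\end{lema}

\begin{proof}
(i) Let $y'=y-(e\cdot y)e$. The space $\cP$ is the orthogonal sum of the spaces $\cP_j$ of polynomials $e^{2n-j}h(y')$ with $h$ of degree $j$. We have $\|e^{2n-j}h\|^2=\|h\|^2/\binom{2n}j$ and, on $\cP_j$,
$$
e^kV[e^k]=\mu_{k,j}V,\qquad\mu_{k,j}=\binom{2n-k}j\Big/\binom{2n}j\le\Big(1-\frac k{2n}\Big)^j.
$$
Split $\tr V$ into $V[e^2]$ and the trace in $y'$. This gives $M=M^0+M^1$, where
\begin{gather*}
M^0V=(1-\lambda)e^nV[e^n]+\tfrac\lambda2e^{n+1}V[e^{n+1}]+\tfrac\lambda2e^{n-1}V[e^{n-1}],\\
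(M^1)^*(e^{2n-j}h)=\tfrac\lambda2\mu_{n+1,j}\,e^{2n-j-2}|y'|^2h .
\end{gather*}
The last expression vanishes for $j\ge n$. Therefore $\|M^1\|\le\sup_j\sqrt N2^{-j}(j+2)/n$. On $\cP_j$ the operator $M^0$ is multiplication by a number $\nu_j$, with $\nu_0=1$, $\nu_1=\frac12$, $0\le\nu_j\le(\frac{n+1}{2n})^j$ and $\nu_j\to2^{-j}$. The two inequalities follow from the formulas for $M$ and $M^0$.

(ii) Take $Z_v=\sum_k\zeta_k\,e^{2n-2k-1}v\,|y'|^{2k}$ with
$$
\zeta_0=1,\qquad(1-2\nu_{2k+1})\zeta_k=\lambda\mu_{n+1,2k-1}\zeta_{k-1}.
$$
The recursion terminates and gives $2M^*Z_v=Z_v$. It also gives $0\le\zeta_k\le2^{-k(k-1)}$. The $k$-th term of $\langle V,Z_v\rangle$ is at most $\zeta_kN^{k/2}\|V[e^{2n-2k-1}]\|$. The terms with $2n-2k-1\le n+q$ add up to $O(e^{-n^{5/4}})\|V\|$, and the first inequality follows.

The second follows from the first and \eqref{urn}, because each factor receives at most $n+1$, hence at least $q$, of the $n+q+1$ copies of $e$. For the third, note in addition that contraction with $f^{2n}$ inserts at least $n-1$ copies of $f$ in $V$.

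(iii) As $n\to\infty$ the recursion becomes $(1-4^{-k})\zeta_k=2\lambda_*4^{-k}\zeta_{k-1}$. This is the recursion for the Taylor coefficients of $g$, since $g(\xi)=(1+\frac{\lambda_*}2\xi)g(\xi/4)$.

Let $|a-n|\le1$. The scalar product of $(e+t_1)^a(e+t_2)^{2n-a}$ with $e^{2n-j}h$ is the expected value of $h[\tau_1\cdots\tau_j]$, where the $\tau_i$ are drawn without replacement from $a$ copies of $t_1$ and $2n-a$ copies of $t_2$. It tends to $h(\frac{t_1+t_2}2)$. For $h=v|y'|^{2k}$ it is bounded by $|v|\max\{|t_1|,|t_2|\}^{2k+1}$, also for complex $t_1,t_2$. By dominated convergence and Cauchy's estimates,
$$
\langle(e+t_1)^a(e+t_2)^{2n-a},Z_v\rangle\to\tfrac12g(\eta/4)\,(t_1+t_2)\cdot v
$$
locally in $C^1$. Now use \eqref{prod}. The coefficients of its three terms add up to $\omega^n(1+\frac\lambda2\xi)$.
\end{proof}

\subsection{A balanced network}

For $\mathbf e=(e_1,\dots,e_K)\in(S^{N-1})^K$ put $c_{ij}=e_i\cdot e_j$. Let $d_{ij}=\arccos|c_{ij}|$ be the distance in projective space, and $\nabla_l$ the spherical gradient in $e_l$.

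\begin{lema}\label{lem-net}
There is $\rho\in(1,1.1)$ such that, for some arbitrarily small values of $\theta>0$, there is a configuration $\mathbf e^0$ which spans $\R^N$ and has the following properties.

{\rm(i)} The least of the distances $d_{ij}$, $i\ne j$, is $\theta$. The pairs at this distance will be called links. The only triple of distinct indices that maximizes $|c_{ij}c_{jk}c_{ik}|$ is $\{1,2,3\}$, and
$$
c_{12}=c_{13}=\cos\theta,\qquad c_{23}=\cos\theta',\qquad\theta'^2=\rho\theta^2+O(\theta^4).
$$

{\rm(ii)} Let $\Sigma\subset(S^{N-1})^K$ be a submanifold through $\mathbf e^0$ complementary to its orbit under rotations. With $ij$ running over the links, consider the system
\begin{equation}\label{limit}
\Xi e_l+\sum_{ij}w_{ij}\nabla_ld_{ij}=0\quad(1\le l\le K),\qquad d_{ij}=\vartheta,\qquad\sum_{ij}w_{ij}=1,
\end{equation}
in the unknowns $\mathbf e\in\Sigma$, $\Xi\in\so$, $w$ and $\vartheta$. It has a nondegenerate solution $(\mathbf e^0,0,w^0,\theta)$ with all $w^0_{ij}>0$.
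\end{lema}

\begin{proof}
Consider unit vectors $v_0,\dots,v_N$ whose only linear relation, up to a factor, is $\sum\mu_iv_i=0$ with all $\mu_i>0$. Join $v_i$ to $-v_j$ by the shortest arc, of length $\ell_{ij}<\pi$. In projective space this gives one arc for each pair $\{i,j\}$. Two arcs meet only at common ends: any three of the $v_i$ are independent, and no relation has coefficients of both signs. The unit tangent at $v_i$ is $-v_j^\perp/\sin\ell_{ij}$, where $\perp$ denotes the component orthogonal to $v_i$.

We now choose the angles between the arcs at the junctions $v_i$. For the regular simplex they are obtuse. Linear maps followed by normalization deform it into systems with an arbitrarily small angle. Hence the least angle $\phi$ satisfies $\rho:=2-2\cos\phi\in(1,1.1)$ on a nonempty open set of systems. The cosines of the angles are distinct analytic functions of the $v_i$, so on a smaller open set the least angle is attained only once.

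The length vectors $(\ell_{ij})$ of these systems fill an open piece of the hypersurface where the Gram determinant vanishes. Its normal is $(\mu_i\mu_j\sin\ell_{ij})$, which has positive entries. So the hypersurface is transversal to the rays from the origin, and we can take all ratios of lengths rational. Fix such a system. Divide all the arcs into pieces of a common small length $\theta$, and let $\mathbf e^0$ consist of the division points and the junctions.

Two points on different arcs at distance $O(\theta)$ lie a bounded number of steps $a,b\ge1$ from a common junction. If the angle there is $\psi$, their squared distance is
$$
\theta^2\big((a-b)^2+ab(2-2\cos\psi)\big)+O(\theta^4).
$$
So the links are the consecutive points on the arcs, and they form no triangle. The next distance $\theta'$ is attained only once, for $a=b=1$ and $\psi=\phi$. This proves (i).

Give each link on the arc $\{i,j\}$ a weight proportional to $\mu_i\mu_j\sin\ell_{ij}$. Then \eqref{limit} holds at the interior points, and it holds at the junctions because $\sum_j\mu_jv_j^\perp=0$.

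Denote by dots a solution of the linearized system. The vector $(\sum w_{ij}\nabla_ld_{ij})_l$ is always orthogonal to the infinitesimal rotations and vanishes at our solution, so $\dot\Xi=0$. Also $\dot\vartheta=\sum w^0_{ij}\dot d_{ij}=0$, so $\dot d_{ij}=0$ on all links. Summing along the arcs, the scalar products of the junctions are stationary. Thus $\dot v_i=Yv_i$ for some $Y\in\so$.

Subtract this rotation from $\dot{\mathbf e}$. The displacements along each arc then vanish. Those normal to an arc with $k$ links satisfy
$$
x_{a+1}+x_{a-1}=2\cos\theta\,x_a,\qquad x_0=x_k=0,
$$
and vanish because $0<k\theta<\pi$. So $\dot{\mathbf e}$ is an infinitesimal rotation tangent to $\Sigma$, that is, $\dot{\mathbf e}=0$.

It follows that $\dot w$ has a constant value $b_{ij}\sin\ell_{ij}$ on the arc $\{i,j\}$, with $\sum_jb_{ij}v_j^\perp=0$ at $v_i$. This forces $b_{ij}=b_i\mu_j$, and by symmetry $b_{ij}=b\mu_i\mu_j$. The normalization gives $b=0$.
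\end{proof}

Put $c=\cos\theta$ and $c'=\cos\theta'$. For $l=1,2,3$ let $G_l$ be the number $G$ of Lemma~\ref{lem-bump}(iii) for $e=e_l^0$, where $f_1,f_2$ are the other two points of the triple. Clearly $G_2=G_3$. The next computation is the source of the rotation.

\begin{lema}\label{lem-G}
$\displaystyle\log\frac{G_1}{G_2}=-\Big(\frac{\lambda_*}{12}+\frac{\lambda_*^2}{10}\Big)\rho(\rho-1)\theta^4+O(\theta^6)$.
\end{lema}

\begin{proof}
We have
\begin{align*}
\xi_1&=\frac2{c'}-2,&\eta_1&=\frac{2+2c'}{c^2}-4,\\
\xi_2&=\frac1{c'}+\frac{c'}{c^2}-2,&\eta_2&=\frac1{c^2}+\frac1{c'^2}+\frac2{c'}-4.
\end{align*}
Thus $(\xi_1,\eta_1,\xi_2,\eta_2)=\theta^2(\rho,4-\rho,1,1+2\rho)+O(\theta^4)$. By the product formula for $g$,
$$
\log G=\frac{\lambda_*}2\Big(\xi+\frac\eta3\Big)-\frac{\lambda_*^2}8\Big(\xi^2+\frac{\eta^2}{15}\Big)+O(\theta^6).
$$
It remains to note that
\begin{align*}
\xi_1-\xi_2+\frac{\eta_1-\eta_2}3&=\frac{1-c'}3\Big(\frac1{c^2}-\frac1{c'^2}\Big)=-\frac16\rho(\rho-1)\theta^4+O(\theta^6),\\
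\xi_1^2-\xi_2^2+\frac{\eta_1^2-\eta_2^2}{15}&=\frac45\rho(\rho-1)\theta^4+O(\theta^6).\qedhere
\end{align*}
\end{proof}

\subsection{Gluing the bumps}

\begin{proof}[Proof of Theorem~\ref{teo-pol}]
As $\theta\to0$, the numbers
$$
\Big(\frac{1+c^2}2\Big)^{1/2},\qquad\Big(\frac{5+4c^2}9\Big)^{3/4},\qquad\frac{6+10c^2}{16}
$$
are powers of $c$ with exponents tending to $\frac12$, $\frac23$ and $\frac54$. We fix $\theta$ so small that these exponents exceed $0.499$, $0.666$ and $1.249$, that $c'>c^{1.1}$, and that $G_1\ne G_2$.

Write $z_i=|e_i\cdot z|$. By \eqref{amgm}, in a fixed neighbourhood of $\mathbf e^0$ and for $i\ne j$,
\begin{equation}\label{zz}
|c_{ij}|\le c^{0.999},\quad z_iz_j\le c^{0.499},\quad z_iz_jz_l\le c^{0.666},\quad z_iz_jz_kz_l\le c^{1.249}.
\end{equation}
In the third inequality $l$ is arbitrary. In the fourth, $k\ne l$ and $\{k,l\}\ne\{i,j\}$. We work in this neighbourhood, with
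$$
\delta=c^n,\qquad|X|\le\delta^{1.9}.
$$
Put $E_l=e_l^{2n}$, $A=\sum E_l$, $B_{ij}=2E_i\bullet E_j$ and $B=\sum_{i<j}B_{ij}$. Then
\begin{equation}\label{FW}
\cF(A+W,X)=W-2A\bullet W-B-W\bullet W-D_XA-D_XW.
\end{equation}
From \eqref{insert}, \eqref{prod} and \eqref{zz}, with the same conventions on the indices,
\begin{equation}\label{est}
\begin{gathered}
\|B_{ij}\|\le C\delta^{1.49},\qquad\|B_{ij}[e_l^q]\|\le C\delta^{1.66},\\
|c_{kl}|^q\|V[e_k^qe_l^q]\|\le C\delta^{1.49}\|V\|,\qquad|c_{kl}|^q\|B_{ij}[e_k^qe_l^q]\|\le C\delta^{3.24}.
\end{gathered}
\end{equation}

\emph{Step 1: the correction.} Let $M_l$, $M_l^0$, $Z_{l,v}$ be given by Lemma~\ref{lem-bump} for $e=e_l$. Let $\pi_l$ and $\pi$ be the orthogonal projections on $\cK_{e_l}$ and on $\cK=\sum_l\cK_{e_l}$, and put $S=I-2\sum M_l$.

Lemma~\ref{lem-bump}(i), \eqref{sphere} and \eqref{zz} give $M_i^0M_j^0=o(1)$ for $i\ne j$. Since $\pi_l=2\pi_lM_l^0$, the spaces $\cK_{e_l}$ are almost orthogonal, $\pi=\sum\pi_l+o(1)$ and $\pi S=o(1)$. Let $R_l$ be the inverse of $I-2M_l^0$ on $\cK_{e_l}^\perp$, extended by zero. Then $\|R_l\|\le3$ and
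$$
\Big(I+2\sum R_lM_l^0\Big)S=I-\pi+o(1).
$$
Therefore $(I-\pi)S$ has a uniformly bounded inverse on $\cK^\perp$.

Since $D_XA\in\cK$ and $\|D_X\|\le2n|X|$, the contraction principle gives $W=W(\mathbf e,X)\in\cK^\perp$ such that
$$
\cF(A+W,X)\in\cK,\qquad\|W\|\le C\delta^{1.49}.
$$
The polynomial $W'=W-(I-\pi)B$ satisfies
$$
(I-\pi)SW'=(I-\pi)\big(2A\bullet(I-\pi)B+W\bullet W+D_XW\big).
$$
By Lemma~\ref{lem-bump}(i) and \eqref{est}, both $A\bullet B$ and $\pi B$ are $O(\delta^{1.66})$. Hence
\begin{equation}\label{WB}
\|W-B\|+\|W[e_l^q]\|\le C\delta^{1.66}.
\end{equation}

\emph{Step 2: the reduced equations.} By Lemma~\ref{lem-bump}(ii), the pairing of the polynomials $2n\,e_j^{2n-1}v'$ with the $Z_{l,v}$ has matrix $I+o(1)$. So $P=A+W$ solves $\cF=0$ if and only if all the products $\langle\cF,Z_{l,v}\rangle$ vanish.

We pair \eqref{FW} with $Z_{l,v}$. The term $W-2E_l\bullet W$ gives zero, and $-D_XE_l=2n\,e_l^{2n-1}(Xe_l)$ gives $Xe_l\cdot v$. By Lemma~\ref{lem-bump}(ii), \eqref{est} and \eqref{WB}, the other terms containing $D_X$, and $W\bullet W$, give $O(\delta^{3.3})$. For $j\ne l$ the term $E_j\bullet(W-B_{jl})$ gives $O(\delta^{1.49+1.66}+\delta^{3.24})$. By $O(N)$-equivariance there is a function $\varphi_n$, independent of $j$ and $l$, such that
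$$
\langle B_{jl}+2E_j\bullet B_{jl},Z_{l,v}\rangle=\varphi_n(c_{jl})\,e_j\cdot v .
$$
Altogether,
\begin{equation}\label{red}
\langle\cF,Z_{l,v}\rangle=Xe_l\cdot v-\sum_{j\ne l}\varphi_n(c_{jl})\,e_j\cdot v-\sum_{\substack{i<j\\ i,j\ne l}}\langle B_{ij},Z_{l,v}\rangle+O(\delta^{3.15}).
\end{equation}
Lemma~\ref{lem-bump}(ii) also gives
\begin{equation}\label{three}
|\langle B_{ij},Z_{l,v}\rangle|\le C|c_{ij}c_{il}c_{jl}|^q+Ce^{-n^{5/4}},\qquad|\langle E_j\bullet B_{jl},Z_{l,v}\rangle|\le C\delta^{2.98},
\end{equation}
where the first bound allows $l\in\{i,j\}$.

\emph{Step 3: solution of the reduced equations.} Regard all terms as functions of $\mathbf e$ and $\delta^{-1.9}X$. By implicit differentiation, their derivatives of order $k$ are $O(n^{C_k})$. Interpolation between $C^0$ and $C^k$ then shows that a term of size $O(\delta^a)$ is $O(\delta^{a'})$ in $C^1$ for every $a'<a$.

By \eqref{three}, after shrinking the neighbourhood there is $\chi>0$ with the following property. All terms in \eqref{red}, other than the first and the pair terms of links, are $O(\delta^{2+2\chi})$ in $C^1$. For a link, Lemma~\ref{lem-bump}(iii) with $f_2=e$ gives $\varphi_n(c_{jl})\,e_j\cdot v=-f_n(d_{jl})\nabla_ld_{jl}\cdot v$, where
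$$
f_n(d)\cos^{-2n}d\to\tan d\;g(\tan^2d)>0\quad\text{in $C^1$ near }d=\theta.
$$
Introduce unknowns $(\Xi,w,\vartheta)$ near $(0,w^0,\theta)$ by
$$
X=\Xi\cos^{2n}\vartheta,\qquad f_n(d_{ij})=w_{ij}\cos^{2n}\vartheta,\qquad\sum w_{ij}=1.
$$
We keep $\vartheta$ in a fixed interval on which $\delta^{2+\chi}\le\cos^{2n}\vartheta\le\delta^{1.95}$. Divide \eqref{red} by $\cos^{2n}\vartheta$, and take $2n$-th roots in the equations for the $w_{ij}$. The resulting system converges in $C^1$ to \eqref{limit}, with $d_{ij}=\vartheta$ written as $\cos d_{ij}=\cos\vartheta$.

By Lemma~\ref{lem-net} it has a nondegenerate solution for large $n$, with $\mathbf e\to\mathbf e^0$. This gives a zero $(P,X)$ of $\cF$. Varying $(\mathbf e,X)$ along $P=A+W(\mathbf e,X)$ shows that the image of the derivative of $\cF$ contains $\cK$. By Step 1 that image projects onto $\cK^\perp$. So the derivative is onto.

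\emph{Step 4: rotation.} Fix $Y\in\so$, take $v=Ye_l$ in \eqref{red}, and sum over $l$. The pair terms cancel exactly, because $e_j\cdot Ye_l+e_l\cdot Ye_j=0$. Let $\omega=c_{12}c_{13}c_{23}$, which tends to $c^2c'>c^{3.1}$. The remainder is $o(\omega^n)$. By \eqref{three} and Lemma~\ref{lem-net}(i), so are the contributions of all triples other than $\{1,2,3\}$. Lemma~\ref{lem-bump}(iii) yields
$$
\omega^{-n}\sum_lXe_l\cdot Ye_l\to\sum_{l=1}^3G_ls_l,\qquad s_l=\sum_{j\le3,\,j\ne l}\frac{e^0_j\cdot Ye^0_l}{e^0_j\cdot e^0_l}.
$$
Since $s_1+s_2+s_3=0$, the limit is $(G_1-G_2)s_1$. The vector $e_2^0+e_3^0$ is not parallel to $e_1^0$, so $s_1\ne0$ for a suitable $Y$. Hence $X\ne0$. As in Step 2, $\langle D_XP,Z_{l,v}\rangle=-Xe_l\cdot v+o(|X|)$. The $e_l$ span $\R^N$, so $D_XP\ne0$.

\emph{Step 5: positivity.} Let $|x|=1$ and $\mu=\max_l|e_l\cdot x|$. Then $\mu\ge\mu_0>0$ and $A(x)\ge\mu^{2n}$. Put $a_k=\mu^{-k}\|W[x^k]\|$, so that $a_k\le a_{k-1}/\mu_0$. It suffices to show that $a_{2n}<1$.

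We have $\|A[x^k]\|\le K\mu^k$ and, by \eqref{prod}, $\|B[x^k]\|\le C\delta^{0.9}\mu^k$. Also $\|(D_XP)[x^k]\|\le2n|X|\,\|P[x^{k-1}]\|$. Apply \eqref{urn} to the equation
$$
W=B+D_XP+(2A+W)\bullet W.
$$
As long as $a_j\le1$ for $j<k$, we get $a_k\le C\delta^{0.9}+C\,\mathbb Ea_J$. For each of the three urns, $J$ has mean at most $0.6k$ and variance at most $k/4$. By Chebyshev's inequality,
\begin{equation}\label{rec}
a_k\le C_1\Big(\delta^{0.9}+\max_{j\le3k/4}a_j+\frac1k\max_{j\le k}a_j\Big),\qquad C_1\ge1.
\end{equation}
Fix $k_0\ge4C_1$, and $\Lambda$ with $C_1(4/5)^\Lambda\le\frac14$. We claim that, for large $n$,
$$
a_k\le b_k:=\delta^{0.9}(k+1)^\Lambda<1\qquad\text{for all }k\le2n.
$$
For $k\le k_0$ this follows from $\|W\|\le C\delta^{1.49}$. At a first index $k>k_0$ where it fails, \eqref{rec} would give $a_k\le\frac14b_k+\frac14b_k+\frac14a_k$, which is absurd. Thus $P(x)>0$.
\end{proof}

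\section{Rotating profiles}\label{sect-prof}

Write $\kappa=2n+\eps$. Small $\eps>0$ corresponds to $p$ slightly below $p_n$. Put $b=(m-1)\alpha$ and $\gamma=1+m\alpha$. For $0\le\tau\le1$, and with $\sigma=1+\tau\eps\phi$, define
$$
\cA_\tau\phi=\sigma^{-b}\Big(\Delta\phi-\tau\eps\gamma\frac{|\nabla\phi|^2}\sigma\Big)-y\cdot\nabla\phi-\eps D_X\phi+\kappa\phi .
$$
A direct computation shows that, with
\begin{equation}\label{Fphi}
F=(1+\eps\phi)^{-\alpha},\qquad\Omega=\eps X,
\end{equation}
the function $F(e^{s\Omega}y)$ solves \eqref{resc} if and only if $\cA_1\phi=0$. The parameter $\tau$ will serve for a homotopy to a linear problem.

\subsection{The bifurcation equation}

Let $\cL=\Delta-y\cdot\nabla$, acting in $L^2$ of the standard Gaussian measure. Its eigenfunctions are the Hermite polynomials $H_P=e^{-\Delta/2}P$, with $P$ homogeneous, and $\cL H_P=-(\deg P)H_P$. The map $P\mapsto H_P$ commutes with partial derivatives and with $D_X$. We use the classical product formula \cite{J},
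$$
H_PH_R=\sum_j\frac1{j!}H_{\nabla^jP\cdot\nabla^jR}.
$$
Define $\Pi f\in\cP$ by requiring that $H_{\Pi f}$ be the orthogonal projection of $f$ on $\ker(\cL+2n)$. Functions defined on a ball are extended by zero. Fix a linear right inverse $\iota:\cP\to C_c^\infty(B_1)$ of $\Pi$.

Let $b_n=1-1/n$ and $\gamma_n$ be the values of $b$ and $\gamma$ at $p=p_n$, and put $\mathcal N(\phi)=b_n\phi\Delta\phi+\gamma_n|\nabla\phi|^2$. For $P\in\cP$ the product formula gives
$$
Q(P):=\Pi\mathcal N(H_P)=\frac{\gamma_n|\nabla^nP|^2+b_n\nabla^{n-1}P\cdot\nabla^{n-1}\Delta P}{(n-1)!}.
$$
Now $\nabla^kP(y)=\frac{(2n)!}{(2n-k)!}P[y^{2n-k}]$. So $Q(P)$ is a positive constant times $P\bullet P$, with
$$
\lambda=\lambda_n=\frac{nb_n}{(n+1)\gamma_n+nb_n}\to\frac{m-1}{3m-2}\in(0,1).
$$

From now on $n$ is large and fixed, and constants may depend on it. By Theorem~\ref{teo-pol}, there is a ball $\cU$ in an affine subspace of $\cP\times\so$, of dimension $\dim\cP$, on which
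$$
\mathcal G(P,X)=P-D_XP-Q(P)
$$
has degree $\pm1$, with no zeros on $\partial\cU$. We take it so small that, on $\overline\cU$,
\begin{equation}\label{onU}
D_XP\ne0,\qquad3c_0|y|^{2n}\le P(y)\le\tfrac13C_0|y|^{2n},\qquad c_0>0.
\end{equation}
We write $\langle y\rangle=(1+|y|^2)^{1/2}$.

\begin{lema}\label{lem-limit}
Consider a sequence of solutions of $\cA_\tau\phi=\iota V$ in $B_R$, with $\eps\to0$, $R\ge1/\eps$, $V\in\cP$ bounded, $|\phi|\le C\langle y\rangle^{2n+1}$ and $\sigma\ge\frac12$. Assume $(\tau,X,\Pi\phi)\to(\tau_0,X_0,P_0)$. Then $\phi\to H_{P_0}$ locally smoothly, and
$$
V/\eps\to P_0-D_{X_0}P_0-\tau_0Q(P_0).
$$
\end{lema}

\begin{proof}
The function $\psi=\int_0^\phi(1+\tau\eps\xi)^{-\gamma}d\xi$ satisfies
\begin{equation}\label{psi}
\Delta\psi=\sigma^b(y+\eps Xy)\cdot\nabla\psi+\sigma^{b-\gamma}(\iota V-\kappa\phi).
\end{equation}
Here $\psi$, the drift and the source are bounded by a power of $\langle y\rangle$. Apply interior gradient estimates on balls whose radius is a negative power of $\langle y\rangle$. They give $|\nabla\phi|+|\Delta\phi|\le C\langle y\rangle^C$ in $B_{R-1}$. Hence, in that ball,
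$$
\iota V=(\cL+2n)\phi+\eps\big(\phi-D_X\phi-\tau\mathcal N(\phi)\big)+O(\eps^2\langle y\rangle^C).
$$
Integrate against $\ker(\cL+2n)$ with the Gaussian weight. The boundary terms are $O(e^{-R^2/4})=o(\eps)$, so $V=O(\eps)$.

By Schauder estimates the sequence is locally compact in $C^\infty$. Each limit has polynomial growth and solves $(\cL+2n)\phi=0$, so it equals $H_{P_0}$. Finally divide the integrated identity by $\eps$ and use dominated convergence.
\end{proof}

\subsection{Barriers and existence}

Let $r=|y|$ and $\phi_\pm=k(r^\kappa\pm r^{\kappa-1})$, with $k>0$. Then
$$
-y\cdot\nabla\phi_\pm-\eps D_X\phi_\pm+\kappa\phi_\pm=\pm kr^{\kappa-1}.
$$
For $r\ge2$ the diffusion terms are $O(kr^{\kappa-2})$, because $\sigma\ge1$ and $\tau\eps/\sigma\le1/\phi_\pm$. So there is $r_0\ge2$, independent of $k,\tau,X$ and of small $\eps$, such that
\begin{equation}\label{barrier}
\cA_\tau\phi_+>0>\cA_\tau\phi_-\qquad\text{for }r\ge r_0.
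\end{equation}
Put $\underline\phi=c_0(r^\kappa+r^{\kappa-1})$ and $\overline\phi=C_0(r^\kappa-r^{\kappa-1})$ for $r\ge r_0$. Note that $2\underline\phi<\overline\phi$ there. By \eqref{onU}, after enlarging $r_0$ we can extend both functions continuously and with uniform bounds to $B_{r_0}$, so that
\begin{equation}\label{margin}
\underline\phi+1\le H_P\le\overline\phi-1\qquad\text{in }\overline B_{r_0},
\end{equation}
for all $(P,X)\in\overline\cU$ and all small $\eps$.

\begin{proof}[Proof of Theorem~\ref{teo-spiral}]
For $R\ge1/\eps$ consider the following problem in the unknowns $(\phi,V,P,X)$:
\begin{gather}
\cA_\tau\phi=\iota V\ \text{ in }B_R,\qquad\phi=2\underline\phi\ \text{ on }\partial B_R,\qquad\Pi\phi=P,\label{h1}\\
V=\eps(1-\tau)Q(P).\label{h2}
\end{gather}
Let $\mathcal O$ be the bounded open set defined by
$$
\underline\phi<\phi<\overline\phi\ \text{ in }\overline B_R,\qquad\|\phi\|_{C^1(\overline B_R)}<C_{\eps,R},\qquad\|V\|<1,\qquad(P,X)\in\cU.
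$$
The constant $C_{\eps,R}$ is larger than the bound that \eqref{psi} gives for solutions between the barriers. For small $\eps$ we have $\sigma\ge\frac12$ in $\overline{\mathcal O}$. Solving for $\Delta\phi$ and inverting the Dirichlet Laplacian turns the problem into a compact perturbation of the identity.

We claim that for small $\eps$, uniformly in $\tau$ and $R$, there is no solution on $\partial\mathcal O$. By Lemma~\ref{lem-limit} and \eqref{h2}, solutions in $\overline{\mathcal O}$ satisfy, as $\eps\to0$,
$$
\phi-H_P\to0\ \text{ in }\overline B_{r_0},\qquad V\to0,\qquad\mathcal G(P,X)\to0.
$$
Thus $(P,X)\notin\partial\cU$, and by \eqref{margin} $\phi$ does not touch the barriers in $\overline B_{r_0}$. A contact in $r_0<r<R$, where $\cA_\tau\phi=0$, would contradict \eqref{barrier}. The claim follows, so the Leray--Schauder degree does not depend on $\tau$.

For $\tau=0$ and given $(P,X)\in\overline\cU$, \eqref{h1} is a linear Fredholm problem of index zero for $(\phi,V)$. The maximum principle holds in $r_0<r<R$, where $\overline\phi$ is a positive strict supersolution. Put $\Theta=\max_{\overline B_{r_0}}|\phi|+\|V\|$. Then $|\phi|\le C(1+\Theta)\langle y\rangle^\kappa$, and $|\phi|\le C\Theta\langle y\rangle^\kappa$ for the homogeneous problem.

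Suppose that, along a sequence $\eps\to0$, either the homogeneous problem has a nonzero solution or $\Theta\to\infty$. Lemma~\ref{lem-limit} then applies to $(\phi,V)/\Theta$ with $P_0=0$, and contradicts the normalization. So for small $\eps$ problem \eqref{h1} has a unique solution, and $\Theta$ is bounded. By Lemma~\ref{lem-limit}, \eqref{margin} and the maximum principle, this solution lies strictly between the barriers, and $V/\eps=P-D_XP+o(1)$ uniformly on $\overline\cU$.

Equation \eqref{h2} thus reduces to $\mathcal G(P,X)+o(1)=0$, and the degree is $\pm1$. Consequently there is a solution for $\tau=1$, where $V=0$.

Keep $\eps$ fixed and let $R\to\infty$. By elliptic estimates a subsequence converges to a smooth entire solution of $\cA_1\phi=0$, with $\underline\phi\le\phi\le\overline\phi$ and $(\Pi\phi,X)\in\overline\cU$. Define $F$ and $\Omega$ by \eqref{Fphi}. The two-sided bound on $F$ follows from $\alpha\kappa=2/(p-m)$. If $D_X\phi$ vanished identically, then $\phi$, and hence $\Pi\phi$, would be invariant under the rotations $e^{sX}$. This contradicts \eqref{onU}.
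\end{proof}

For later use we note that, as $\eps\to0$, we have $\Omega\to0$, $\sup F\to1$, and $F\to1$ locally smoothly.

\section{Compactly supported data and localized reaction}\label{sect-data}

We now truncate $F$ and correct finitely many modes by a topological argument, in the tradition of \cite{Br,MZ}.

Let $\ell\ge2/\eps$. Choose $T$ so that $\ell_1=c_*LT^{-\beta}\ge\ell$, and put $s_0=-\beta\log T$. We pass to the rotating frame by setting $\widetilde U(y,s)=U(e^{-(s+s_0)\Omega}y,s+s_0)$. Then \eqref{main} becomes, for $s>0$,
\begin{equation}\label{rot}
\widetilde U_s=\frac1m\Delta\widetilde U^m-(y+\Omega y)\cdot\nabla\widetilde U+\frac2{p-m}\big(\mathbf 1_{\{|y|<\ell_1e^s\}}\widetilde U^p-\widetilde U\big).
\end{equation}
Let $\mathcal H$ be the space of polynomials of degree at most $2n$. Let $\Pi_+$ be the Gaussian orthogonal projection on it, and $\iota_+:\mathcal H\to C_c^\infty(B_1)$ a linear right inverse. Fix $\zeta\in C_c^\infty(\R^N)$ with $0\le\zeta\le1$ and $\zeta=1$ in $B_1$. We take
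$$
\widetilde U(y,0)=\zeta(y/\ell)F(y)+\iota_+h,\qquad h\in\mathcal H,
$$
and put $w=\widetilde U-F$.

By \eqref{barrier}, the function $\overline F=(1+\frac\eps2\underline\phi)^{-\alpha}$ is a supersolution of \eqref{rot} in $|y|\ge r_0$, and $F<\overline F$ there. Choose $\nu\in(0,\eps)$ such that $F+\nu<\overline F$ on $|y|=r_0$. Call a pair $(h,S)$, $S\ge0$, \emph{admissible} if the solution is bounded on $[0,S]$ and
$$
|w|<\nu\qquad\text{in }\overline B_{1/\eps}\times[0,S].
$$
For such pairs the initial value is nonnegative, $h$ is bounded, and comparison gives
\begin{equation}\label{upper}
\widetilde U\le\overline F\ \text{ for }|y|\ge r_0,\qquad0\le\widetilde U\le2\ \text{ everywhere}.
\end{equation}
The admissible set is relatively open. At its limit points the solution still exists on $[0,S]$, \eqref{upper} holds, and $|w|\le\nu$ in $\overline B_{1/\eps}$. We measure $w$ in the norm $\|w\|_*=\int|w|e^{-\langle y\rangle}dy$.

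\begin{lema}\label{lem-dich}
There is $C_2$ such that, for all small $\eps$, the following holds. If $(h,S)$ is in the closure of the admissible set and $\Pi_+w(S)=0$, then
$$
\|w(s)\|_*\le C_2e^{-\ell/2}e^{-s/2},\qquad0\le s\le S.
$$
\end{lema}

\begin{proof}
The difference satisfies a linear equation
$$
w_s=\Delta(a_1w)-(y+\Omega y)\cdot\nabla w+a_0w+f.
$$
The coefficients $a_1\ge0$ and $a_0$ are difference quotients, uniformly bounded by \eqref{upper}. The source $f$ is bounded and supported in $|y|\ge\ell e^s$. Hence
\begin{equation}\label{small}
\|f(s)\|_*\le Ce^{-\ell/2}e^{-s},\qquad\|w(0)-\iota_+h\|_*\le Ce^{-\ell/2}.
\end{equation}
On compact sets $\widetilde U\to1$ as $\eps\to0$, uniformly in time. By parabolic regularity, $a_1\to1$ and $a_0\to2n$ smoothly on those sets, up to $s=0$.

The weight $\varrho=e^{-\langle y\rangle}$ satisfies $|\Delta\varrho|\le C\varrho$ and $\operatorname{div}((y+\Omega y)\varrho)\le(C-|y|)\varrho$. So Kato's inequality gives, for a fixed radius $r_1$,
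\begin{equation}\label{kato}
\frac d{ds}\|w\|_*\le-\|w\|_*+C\int_{B_{r_1}}|w|+\|f\|_*.
\end{equation}

Suppose the lemma is false. Then there is a sequence of solutions $w^j$, with $\eps_j\to0$, such that $e^{\ell_j/2}\max_se^{s/2}\|w^j(s)\|_*\to\infty$. Let the maximum be attained at $s_j$, and put
$$
v_j(s)=w^j(s+s_j)/\|w^j(s_j)\|_*,\qquad-s_j\le s\le S_j-s_j.
$$
Then $\|v_j(0)\|_*=1$ and $\|v_j(s)\|_*\le e^{-s/2}$. If $s_j$ is bounded, then by \eqref{small} the initial values of $v_j$ coincide on compact sets with a bounded sequence in $\iota_+\mathcal H$.

By local parabolic estimates, a subsequence converges locally uniformly, up to the finite ends of the time interval. The limit $v$ solves $v_s=(\cL+2n)v$ on a closed interval $I\ni0$, possibly a point, and $\|v(s)\|_*\le e^{-s/2}$. The Hermite coefficients pass to the limit, and those of degree $k$ are multiples of $e^{(2n-k)s}$.

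The coefficients with $k\le2n$ vanish. This follows from the final condition if $I$ is bounded above, and from the decay of $v$ otherwise. If $I$ is unbounded below, the bound on $v$ excludes the coefficients with $k>2n$ as well. Then $v=0$, because the Fourier transform of $ve^{-|y|^2/2}$ is entire and vanishes to infinite order at the origin. If $I$ is bounded below, the initial value of $v$ lies in $\iota_+\mathcal H\cap\ker\Pi_+=\{0\}$, and again $v=0$.

Now integrate \eqref{kato} for $v_j$ over $[-t_j,0]$, where $t_j=\min\{1,s_j\}$. By \eqref{small},
$$
1\le e^{-t_j}\|v_j(-t_j)\|_*+o(1).
$$
The first term on the right is at most $e^{-1/2}$ if $t_j=1$, and it tends to zero if $t_j=s_j<1$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{teo-data}]
Fix a small $\eps$. Bounded solutions of the porous medium equation with a bounded source have a local modulus of continuity that depends only on the bounds and, near the initial time, on the modulus of the initial value \cite{DB}. Undo the change of variables on time intervals of unit length. It follows that the functions $w(\cdot,s)$ are equicontinuous on compact sets, uniformly in $s$, in $\ell$ and in the admissible pairs.

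Therefore, if $\ell$ is large, the conclusion of Lemma~\ref{lem-dich} implies $|w|\le\nu/2$ in $\overline B_{1/\eps}\times[0,S]$. So the continuous map $(h,S)\mapsto\Pi_+w(S)$ has no zeros on the relative boundary of the admissible set. At $S=0$ it is a translation by $O(e^{-\ell/2})$, and it has degree one if $\ell$ is large. By the general homotopy property of the degree, for every $S$ there is an admissible pair $(h,S)$ with $\Pi_+w(S)=0$.

Let $S\to\infty$ and take a convergent subsequence of the parameters $h$. We obtain a global solution of \eqref{rot} which satisfies \eqref{upper} and $\|w(s)\|_*\le Ce^{-s/2}$. By equicontinuity $w\to0$ locally uniformly. The convergence is uniform in $\R^N$, since $\overline F$ vanishes at infinity.

We return to the original variables. The initial value is smooth, nonnegative and compactly supported, and $\|u(\cdot,t)\|_\infty\sim(T-t)^{-\alpha}$. Estimate \eqref{upper} gives $u(x,t)\le C|x|^{-2/(p-m)}$, so the origin is the only blow-up point.

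Finally, every limit point of $U(\cdot,s)$ has the form $F(Oy)$ with $O$ a rotation. Equation \eqref{resc} is invariant under rotations, and $F$ is not stationary because $D_\Omega F\not\equiv0$. So no limit point is a self-similar profile.
\end{proof}

\end{document}
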